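\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\title[Thin configurations and rational hypergeometric functions]{\bf
Thin configurations of lattice vectors and rational hypergeometric
functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\mat}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Row}{Row}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}
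\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine the support of the simple $A$-hypergeometric module
attached to any nonconfluent configuration and any rational
parameter. We deduce a classification of thin lattice polytopes: a
spanning polytope is thin if and only if it projects along $c$
directions onto a free join with $c+1$ trivially thin factors. We then
describe all stable rational $A$-hypergeometric functions, in
arbitrary dimension and codimension. When they exist, their number is
the M\"obius invariant of a matroid, and iterated residues give a
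basis.
\end{abstract}

\maketitle

\section{Introduction}

A lattice polytope $P$ is called {\em thin} if its local
$h^*$-polynomial
\begin{equation}\label{lstar}
\ell^*_P(t)\ =\ \sum_{\emptyset\leq F\leq P}(-1)^{\dim P-\dim F}\,
h^*_F(t)\,g_{(F,P]^*}(t)
\end{equation}
is zero. Here $h^*_F$ is the Ehrhart $h^*$-polynomial of the face $F$
and $g$ is Stanley's toric $g$-polynomial. The coefficients of
$\ell^*_P$ are the Hodge numbers of the pure part of the primitive
cohomology of a generic hypersurface with Newton polytope $P$. They
are non-negative, and symmetric about $(\dim P+1)/2$. Put
$\deg P=\deg h^*_P$. Polytopes with $\dim P\geq 2\deg P$ are thin, and
are called {\em trivially thin} (see \cite{bkn}).

Gel'fand, Kapranov and Zelevinsky raised the problem of describing
thin simplices \cite[\S 11.4.B]{gkzbook}. Borger, Kretschmer and Nill
\cite{bkn} extended it to polytopes and solved it in dimension at most
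three and for Gorenstein polytopes. Recall that $P$ is {\em spanning}
if its lattice points affinely generate the lattice. They asked
whether every spanning thin polytope is trivially thin or a free join.
Kurylenko and Nill \cite{kn} showed that this is not so; see
\cite{kurylenko,selyanin} for further examples.
Corollary~\ref{polytopes} gives the classification in all dimensions:

\begin{quote}
{\em A spanning lattice polytope is thin if and only if, for some
$c\geq 0$, a lattice projection with $c$-dimensional fibers maps it
onto a free join in which at least $c+1$ factors are trivially thin.}
\end{quote}

\noindent The same corollary contains a criterion for polytopes which
are not spanning.

We obtain this from a theorem on the hypergeometric systems of
\cite{gkz89}. The system attached to a configuration $A\subset\Z^d$
has exactly one simple constituent which does not come from a proper
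face of $A$. Thinness means that this constituent is supported on a
proper subvariety. Theorem~\ref{support} computes its support for
every $A$ and every rational parameter.

Our motivation is the classification of rational $A$-hypergeometric
functions proposed by Cattani, Dickenstein and Sturmfels \cite{rhf}.
Up to differentiation, it reduces to that of the {\em stable}
functions, which no iterated derivative annihilates. Such a function
can exist only if $A$ is thin. The stable functions were described by
residues for Lawrence configurations in \cite{binom}, and for
essential Cayley fourfolds in ${\mathbb P}^6$ by Cattani and
Dickenstein \cite{cd}. All configurations of codimension two were
treated in \cite{cdr}. In Theorem~\ref{rational} we decide for an
arbitrary $A$ whether stable rational functions exist, count them, and
construct a basis. Conjecture~1.3 of \cite{rhf} concerns the shape of
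the non-defective configurations which carry such a function. We do
not address it, and nothing below depends on it.

In \S 2 we cut $A$ into non-defective {\em blocks}. This is the Cayley
decomposition of Furukawa and Ito \cite{fi}, whose Gale dual form
appears in \cite{flags}; we prove the properties of it that we use. A
stationary phase expansion shows that a thin block is trivially thin,
and a matroid on the set of blocks governs the rest. We characterize
the thin blocks by this inequality and do not list them. In \S 3 we
study rational functions through their polar parts, which turn out to
be hypergeometric for a smaller configuration. The paper ends with an
example illustrating both theorems.

\section{Classification of thin configurations}

Let $A=\{a_1,\dots,a_n\}$ be a configuration which generates $\Z^d$.
Points may be repeated. We assume that $A$ is {\em nonconfluent}:
there is a linear form $\alpha\mapsto|\alpha|$, the {\em degree}, with
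$|a_i|=1$ for all $i$. Viewing $A$ as a matrix, we write
$L\subset\C^n$ for its kernel and $\Row(A)$ for its row space. Vectors
in $\C^n$ are multiplied coordinatewise, and $\one=(1,\dots,1)$. For
$S\subset[n]=\{1,\dots,n\}$ we write $x_S$ for the projection of $x$
to $\C^S$. Faces of $A$ are regarded as subsets of $[n]$, and include
$\emptyset$ and $[n]$.

The torus $T=(\C^*)^d$ acts on $\C^n$ by $(t\cdot x)_i=t^{a_i}x_i$.
Put
$$Y\ =\ \overline{T\cdot\one},\qquad \nabla(A)\ =\ \overline{T\cdot L}.$$
These are the cones over the projective toric variety of $A$ and over
its dual. We call $A$ {\em non-defective} if $\nabla(A)$ is a
hypersurface; its equation is then the discriminant $D_A$. A single
point is non-defective, with $D_A=x_1$. Unless otherwise stated, $u$
denotes a generic point of $L$. It is a smooth point of $\nabla(A)$,
with tangent space $L+u\Row(A)$ and conormal space
\begin{equation}\label{conormal}
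\Lambda_u\ =\ \{z\in\Row(A)\ :\ zu\in L\}.
\end{equation}

For $S\subset[n]$, let $A_S=\{a_i:i\in S\}$, let $V_S\subset\C^d$ be
its span, and let $A^S$ be the image of $A_S$ in $\C^d/V_{S^c}$. Each
configuration is considered in the lattice that it generates. The
kernel of $A_S$ is $L_S=L\cap\C^S$, and the kernel of $A^S$ is the
projection $L^S$ of $L$ to $\C^S$. The torus of $A^S$ is a subtorus of
$T$ which moves only $x_S$. If $\{b_1,\dots,b_n\}$ is a Gale dual of
$A$, then $A^S$ is Gale dual to $\{b_i:i\in S\}$. Extending the
terminology of \cite{cd}, we call $S$ {\em splitting} if
$\sum_{i\in S}b_i=0$. This means that $\one_S\in\Row(A)$, that is,
$A^S$ is nonconfluent.

\begin{definition}
Two indices $i,j$ lie in the same {\em block} if $z_i=z_j$ for all
$z\in\Lambda_u$. For a block $J$ put $v_J(u)=\sum_{i\in J}u_ia_i$. We
denote by $\mat(A)$ the matroid of the vectors $v_J(u)$ on the set of
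blocks.
\end{definition}

These notions do not depend on the generic point $u$, and $A$ is
non-defective exactly when there is one block. From now on, {\em
dependent}, {\em circuit} and $\rk$ refer to $\mat(A)$. We identify a
set $S$ of blocks with its union and write $\#S$ for the number of
its blocks. We shall see that each block $J$ is splitting and that
$A^J$ is non-defective. Set
$$Z_S\ =\ \overline{T\cdot\Bigl(\prod_{J\in S}\nabla(A^J)\times
\C^{S^c}\Bigr)}.$$

Let $\DD$ be the Weyl algebra in $x_1,\dots,x_n$. The hypergeometric
ideal $H_A(\beta)\subset\DD$ is generated by the toric operators
$\partial^{\ell_+}-\partial^{\ell_-}$, $\ell\in L\cap\Z^n$, and by the
components of $\sum_i a_ix_i\partial_i-\beta$. Put
$\MM(\beta)=\DD/H_A(\beta)$. A {\em solution of degree $\beta$} in a
$\DD$-module is an element killed by $H_A(\beta)$.

Fix a class $\chi\in\Q^d/\Z^d$. Let $\HH(\chi)$ be the direct sum,
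over $\alpha\in\chi$, of the spaces of polynomial functions on the
affine spaces $\{v\in\C^n:Av=-\alpha\}$. It is a $\DD$-module under
$$(\partial_iq)(v)=q(v+e_i),\qquad (x_iq)(v)=v_i\,q(v-e_i).$$
Let $\omega_\alpha$ be the constant function $1$ in the summand
indexed by $\alpha$. Then
\begin{equation}\label{relations}
\partial_i\omega_\alpha=\omega_{\alpha+a_i},\qquad
\alpha\,\omega_\alpha+\sum_i a_ix_i\,\omega_{\alpha+a_i}=0.
\end{equation}
The element $x^\nu\omega_\alpha$ is the falling factorial
$[v]_\nu=\prod_i v_i(v_i-1)\cdots(v_i-\nu_i+1)$ restricted to
$\{Av=A\nu-\alpha\}$. Since the $[v]_\nu$ form a basis of $\C[v]$, the
$\omega_\alpha$ generate $\HH(\chi)$ over $\C[x]$, with the second
equations in (\ref{relations}) as defining relations. Thus $\HH(\chi)$
is the Fourier transform of the direct image of the connection
$\OO_Tt^\chi$ under $t\mapsto t\cdot\one$ (cf.\ \cite{sw}).

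A point $\alpha$ is {\em interior} if it lies in the interior of the
cone $\sigma$ spanned by $A$. Let $\KK(\chi)\subset\HH(\chi)$ be the
submodule generated by the $\omega_\alpha$ with $\alpha$ interior.
This is the simple module of the Introduction (cf.\ \cite{saito}). Let
$\kappa(\chi)$ be the least degree of an interior point in $\chi$.

\begin{definition}
Let $Z(A,\chi)\subset\C^n$ be the support of $\KK(\chi)$. The pair
$(A,\chi)$ is {\em thin} if $Z(A,\chi)\neq\C^n$. It is {\em trivially
thin} if $\kappa(\chi)+\kappa(-\chi)>d$.
\end{definition}

By Ehrhart reciprocity $\conv(A)$ has degree $d-\kappa(0)$. Hence
$(A,0)$ is trivially thin if and only if $\conv(A)$ is. For a direct
sum of configurations, $\HH$ and $\KK$ are tensor products and the
support is the product of the supports. We write $\chi^S$ and
$\alpha^S$ for the images of $\chi$ and $\alpha$ modulo $V_{S^c}$.

\begin{theorem}\label{support}
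Let $\Theta$ be the set of blocks $J$ such that $(A^J,\chi^J)$ is
trivially thin. Then $Z(A,\chi)=Z_\Theta$, and its codimension is
$\#\Theta-\rk\Theta$. In particular, $(A,\chi)$ is thin if and only if
$\Theta$ is dependent. If $A$ is non-defective, $(A,\chi)$ is thin if
and only if it is trivially thin.
\end{theorem}

We place a lattice polytope $P$ in degree one in a lattice $M$ of rank
$\dim P+1$. The {\em free join} of several polytopes is their convex
hull in the direct sum of these lattices; a single factor is allowed.
A {\em lattice projection} is a degree-preserving surjection of such
lattices.

\begin{corollary}\label{polytopes}
Let $P$ be a lattice polytope and $A$ its set of lattice points.
\begin{itemize}
\item[i)] $P$ is thin if and only if, for every $\chi\in M/\Z A$, the
blocks $J$ with $(A^J,\chi^J)$ trivially thin form a dependent set.
\item[ii)] A spanning $P$ is thin if and only if, for some $c\geq0$,
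a lattice projection with kernel of rank $c$ maps $P$ onto a free join
with at least $c+1$ trivially thin factors.
\item[iii)] A spanning thin $P$ has lattice width one, or is trivially
thin of even dimension.
\item[iv)] If $P$ is spanning and not thin, then
$\deg\ell^*_P=\deg P$.
\end{itemize}
\end{corollary}

We prove these statements after six lemmas. The first two describe the
blocks. Put $W_J=V_J\cap V_{J^c}$, which is the image of $L^J$ under
$A$. For a set $S$ of blocks put $W_S=\sum_{J\in S}W_J$.

\begin{lemma}\label{blocks}
\begin{itemize}
\item[i)] Every block is splitting, and $\Lambda_u$ is the space of
linear relations among the $v_J(u)$.
\item[ii)] The vectors obtained from points of $L$ by rescaling the
blocks are dense in $\bigoplus_JL^J$. Hence $\mat(A)$ is the matroid
of vectors chosen generically and independently in the spaces $W_J$.
\item[iii)] If $S$ is a set of blocks, the blocks of $A^S$ are the
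members of $S$. In particular, each $A^J$ is non-defective.
\item[iv)] Let $C$ be a circuit. Then the $v_J(u)$, $J\in C$, span
$W_C$, and $\mat(A^{C^c})$ is the contraction $\mat(A)/C$. Projection
along $W_C$ maps $A$ onto $A^{C^c}\oplus\bigoplus_{J\in C}A^J$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By biduality \cite[\S1.1]{gkzbook} we have $\Lambda_u\subset Y$.
So $\prod_iz_i^{\ell_i}=1$ on $\Lambda_u$ for all $\ell\in L\cap\Z^n$.
Since $\one\in\Lambda_u$, coordinates from different blocks are
non-zero and non-proportional linear forms on $\Lambda_u$. Unique
factorization gives $\sum_{i\in J}\ell_i=0$ for each block $J$. Thus
every vector constant on blocks lies in $\Row(A)$, and the second
claim follows from (\ref{conormal}).

ii) Let $E=L+\sum_J\C u_J$. This is the preimage under $A$ of the span
of the $v_J(u)$. The rank of the vectors $v_J$ is constant near $u$ in
$L$, so each $z\in\Lambda_u$ extends to a holomorphic family of
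relations. Differentiating in a direction $u'\in L$ gives $zu'\in E$.
Therefore $zE\subset E$. Taking $z$ with distinct values on distinct
blocks, we see that $E$ is stable under all projections
$x\mapsto x_J$. Hence $E=\bigoplus_JL^J$. But $E$ is the image of the
differential of the rescaling map $(z,u')\mapsto zu'$ at $(\one,u)$.

iii) An element of $V_S\cap V_{S^c}$ has the form $Au'_S=-Au'_{S^c}$
with $u'\in L$. Hence
\begin{equation}\label{cap}
V_S\cap V_{S^c}\ =\ W_S\cap W_{S^c}.
\end{equation}
The conormal space of $\nabla(A^S)$ at $u_S$ consists of the
$z\in\Row(A)\cap\C^S$ with $zu\in L^S$. As $L^S\subset E$, such a $z$
differs from an element of $\Lambda_u$ by a vector constant on blocks.
So $z$ is itself constant on blocks, and the conormal space is
\begin{equation}\label{conormalS}
\Bigl\{(z_J)_{J\in S}\ :\ \sum_{J\in S}z_Jv_J(u)\in W_{S^c}\Bigr\}.
\end{equation}
It contains the projection of $\Lambda_u$, so it separates the blocks
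in $S$.

iv) Let $J\in C$. By ii), a generic vector of $W_J$ lies in the span
of the vectors chosen for $C\setminus\{J\}$. Hence all of $W_J$ does.
This gives the first claim, and (\ref{conormalS}) gives the second.
The kernel of the direct sum is $L^{C^c}\oplus\bigoplus_{J\in C}L^J$.
It contains $L$, and by (\ref{cap}) its image under $A$ is $W_C$.
\end{proof}

\begin{lemma}\label{strata}
\begin{itemize}
\item[i)] $Z_S$ is the closure of $\nabla(A)+\C^{S^c}$. It is smooth
at $u$, with conormal space $\Lambda_u\cap\C^S$, and has codimension
$\#S-\rk S$.
\item[ii)] Let $G\subset[n]$. Then
$\nabla(A)\subset\nabla(A_G)\times\C^{G^c}$ if and only if $G$ is a
union of circuits. In that case $\nabla(A_G)\times\C^{G^c}=Z_G$.
\end{itemize}
\end{lemma}

\begin{proof}
The torus $T$ contains the tori of the $A^J$, and these rescale the
blocks. By Lemma~\ref{blocks}~ii), $\nabla(A)$ is therefore the
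closure of $T\cdot\prod_J\nabla(A^J)$. Projecting to $\C^S$ and using
generic smoothness gives i).

The closure of the projection of $\nabla(A)$ to $\C^G$ contains
$\nabla(A_G)$, because $L_G\subset L$. Suppose that the two are equal.
Then $t\cdot u_G\in L_G$ for some $t\in T$, and $(t^{a_i})_{i\in G}$
is conormal to $\nabla(A_G)$ at $u_G$. So $\Lambda_u$ contains a
vector with support $G$, which means that $G$ is a union of circuits.
Conversely, let $z\in\Lambda_u$ have support $G$. Then $zu\in L_G$, so
$u_G\in T\cdot L_G$ and the two varieties are equal.
\end{proof}

In particular, for a circuit $C$ the configuration $A_C$ is
non-defective. Its discriminant $D_C$ is the equation of $Z_C$, and it
involves every variable $x_i$ with $i\in C$.

We write $\partial^{-1}$ for the inverse of
$\partial_1\cdots\partial_n$.

\begin{lemma}\label{simple}
\begin{itemize}
\item[i)] Every non-zero submodule of $\HH(\chi)$ contains
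$\KK(\chi)$. In particular, $\KK(\chi)$ is simple.
\item[ii)] $\HH(\chi)$ is a simple $\DD[\partial^{-1}]$-module. It
equals $\MM(-\alpha)[\partial^{-1}]$ for every $\alpha\in\chi$, and
its solutions of degree $-\alpha$ are the multiples of
$\omega_\alpha$.
\item[iii)] The support of a quotient of $\MM(\beta)$ is a union of
varieties $\nabla(A_G)\times\C^{G^c}$, where $G$ is a face. The
conormal variety of $\nabla(A)$ has multiplicity at most one in the
characteristic cycle of $\MM(\beta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\NN\neq0$ be a submodule. It is graded, since the summands of
$\HH(\chi)$ are the eigenspaces of the Euler operators. The toric
operators act as finite differences along $L$, followed by a shift.
Applying them repeatedly we find that $\NN$ contains some
$\omega_{\alpha_0}$. Hence every $\omega_\alpha$ is killed modulo
$\NN$ by a monomial in the $\partial_i$.

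Suppose that $\omega_\alpha\notin\NN$ for an interior $\alpha$. Its
class generates a graded module over $\C[\N A]$, and an associated
prime of this module corresponds to a face $G\neq[n]$. So there is an
interior $\alpha'$ such that $\omega_{\alpha'}\notin\NN$, while
$\partial_j\omega_{\alpha'}\in\NN$ for all $j\notin G$. Let $\lambda$
be a linear form which is zero on $A_G$ and positive on the other
points. Applying $\lambda$ to (\ref{relations}) gives
$\lambda(\alpha')\omega_{\alpha'}\in\NN$. This is impossible because
$\lambda(\alpha')>0$, and i) follows.

The same finite differences give the first and last claims of ii).
The map $1\mapsto\omega_\alpha$ from $\MM(-\alpha)[\partial^{-1}]$ to
$\HH(\chi)$ is onto. Each graded piece of the source is generated over
$\C[x_1\partial_1,\dots,x_n\partial_n]$ by one Laurent monomial in the
$\partial_i$, subject to the Euler equations. So the map is also
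injective.

Part iii) goes back to \cite{gkz89}. The symbols of the generators of
$H_A(\beta)$ define the set of $(x,y)$ with $y\in Y$ and $xy\in L$.
Its part over the orbit of a face $G$ is irreducible of dimension $n$,
and projects densely to $\nabla(A_G)\times\C^{G^c}$. Over the open
orbit the equations are reduced. Finally, every component of a
characteristic variety has dimension at least $n$.
\end{proof}

\begin{lemma}\label{functorial}
\begin{itemize}
\item[i)] $Z(A,\chi)=Z_G$, where $G$ is a union of circuits, possibly
empty. In particular, $\nabla(A)\subset Z(A,\chi)$.
\item[ii)] If $\pi$ is a lattice projection, then
$Z(A,\chi)\subset\overline{T\cdot Z(\pi A,\pi\chi)}$.
\item[iii)] Let $S$ be splitting. An $A$-homogeneous polynomial in
$x_S$ which vanishes on $Z(A,\chi)$ vanishes on $Z(A^S,\chi^S)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\in\C[x]$, the elements of $\HH(\chi)$ killed by a power of $p$
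form a submodule. By Lemma~\ref{simple}~i), either $p$ acts
injectively on $\HH(\chi)$, or it acts locally nilpotently on
$\KK(\chi)$. The polynomials of the second kind form the ideal of
$Z(A,\chi)$, which is therefore prime. It is also $A$-homogeneous.

For $p=\sum p_\nu x^\nu$ put $[p]=\sum p_\nu[v]_\nu$. Choose
$v_0\in\Q^n$ with $-Av_0\in\chi$. The formula for $x^\nu\omega_\alpha$
shows that an $A$-homogeneous $p$ vanishes on $Z(A,\chi)$ if and only
if
\begin{equation}\label{criterion}
[p^k]=0\ \hbox{ on }\ v_0+m+L,\quad\hbox{for some }k\geq1
\hbox{ and }m\in\Z^n.
\end{equation}
The top degree part of $[p^k]$ is $p^k$. So (\ref{criterion}) implies
that $p$ vanishes on $L$, and $\nabla(A)\subset Z(A,\chi)$. As
$\KK(\chi)$ is a quotient of $\MM(-\alpha)$ for $\alpha$ interior, i)
follows from Lemmas~\ref{simple}~iii) and \ref{strata}~ii).

An $A$-homogeneous polynomial is $\pi A$-homogeneous, and the kernel
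of $\pi A$ contains $L$. Hence (\ref{criterion}) for $\pi A$ implies
(\ref{criterion}) for $A$, which gives ii). If $p\in\C[x_S]$, then
(\ref{criterion}) involves only the projection of $v_0+m+L$ to $\C^S$.
This gives iii).
\end{proof}

The {\em rank} of $\KK(\chi)$ is the dimension of
$\KK(\chi)\otimes_{\C[x]}\C(x)$. It is zero exactly when $(A,\chi)$ is
thin. The next lemma translates known results into our setting; the
computation in i) is that of Denef and Loeser \cite{dl}.

\begin{lemma}\label{rank}
Let $M\supset\Z^d$ be a lattice in $\Q^d$ on which the degree is
integral, and regard $P=\conv(A)$ as a lattice polytope for $M$.
\begin{itemize}
\item[i)] $\ell^*_P(1)$ is the sum of the ranks of the $\KK(\chi)$,
$\chi\in M/\Z^d$.
\item[ii)] If $\chi\in M/\Z^d$ and $(A,\chi)$ is not thin, then
$t^{\kappa(\chi)}$ occurs in $\ell^*_P$.
\item[iii)] For any $\chi\in\Q^d/\Z^d$, the pair $(A,\chi)$ is thin
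if and only if $(A,-\chi)$ is. A trivially thin pair is thin.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U=\C(x)[\sigma\cap M]$ and let $U^\circ$ be the ideal spanned by
the interior points. Let $\mathbf f$ be the regular sequence formed by
the $d$ components of $\sum a_ix_it^{a_i}$. The image $\bar U$ of
$U^\circ/\mathbf fU^\circ$ in $U/\mathbf fU$ is graded by $M/\Z^d$ and
by degree. We use three facts.
\begin{itemize}
\item[a)] The space $\bigoplus_\chi\HH(\chi)\otimes\C(x)$ is spanned
by the $\omega_\alpha$ with $\alpha\in\sigma\cap M$. The graded space
of its filtration by $|\alpha|$ is $U/\mathbf fU$, which has dimension
$h^*_P(1)$ \cite{as,batyrev}.
\item[b)] The Hilbert series of $\bar U$ is $\ell^*_P$
\cite[Proposition~5.5]{bm}.
\item[c)] Since $U^\circ$ is the canonical module of $U$,
multiplication pairs $U/\mathbf fU$ and $U^\circ/\mathbf fU^\circ$
perfectly into the piece of class $0$ and degree $d$. Hence
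$\bar U_{\chi,k}$ is dual to $\bar U_{-\chi,d-k}$ (cf.\ \cite{bm}).
\end{itemize}

The module $\bigoplus_\chi\KK(\chi)$ is the socle of
$\bigoplus_\chi\HH(\chi)$. So it is the Fourier transform of the
direct image of the intersection cohomology module under the finite
map ${\rm Spec}\,\C[\sigma\cap M]\to\C^n$. Along the orbit $O_F$ of a
face $F$, the local intersection cohomology is constant, lies in even
degrees, and has total dimension $g_{(F,P]^*}(1)$ \cite{dl}. In the
Grothendieck group, our module is therefore the sum over $F$ of
$(-1)^{\dim P-\dim F}g_{(F,P]^*}(1)$ times the Fourier transform of
the direct image of $\OO_{O_F}$. By a), the latter has rank
$h^*_F(1)$. Now i) follows from (\ref{lstar}).

By a), the graded space of $\KK(\chi)\otimes\C(x)$ contains
$\bar U_\chi$. By i) and b) the total dimensions agree, so the two are
equal for each $\chi$. If $(A,\chi)$ is not thin, every
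$\omega_\alpha$ is non-zero in $\HH(\chi)\otimes\C(x)$. Then
$\bar U_\chi$ is non-zero in some degree $\leq\kappa(\chi)$. As it
vanishes in degrees $<\kappa(\chi)$, we obtain ii).

If $|\chi|$ is integral, take $M=\Z^d+\Z\chi$. By c),
$\bar U_\chi=0$ if and only if $\bar U_{-\chi}=0$. Moreover
$\bar U_{\chi,k}\neq0$ forces $\kappa(\chi)\leq k$ and
$\kappa(-\chi)\leq d-k$. This proves iii) in that case. Otherwise,
replace $(A,\chi)$ by its direct sum with a single point carrying the
class $\epsilon=-|\chi|$. That summand is not thin, because
$x\omega_\alpha=(1-\alpha)\omega_{\alpha-1}$, and it satisfies
$\kappa(\epsilon)+\kappa(-\epsilon)=1$. So neither thinness nor
trivial thinness is affected.
\end{proof}

Suppose now that $A$ is non-defective. Choose a basis of $\Z^d$ in
which $a_i=(1,a_i')$, and write $\alpha=(|\alpha|,\alpha')$. The
quadratic form $\sum u_iz_i^2$ on $\Row(A)/\C\one$ has radical
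$\Lambda_u/\C\one=0$. Hence its determinant
$$\Hess_A(u)\ =\ \det\Bigl(\sum_i u_i\,a_i'\,{a_i'}^{\,t}\Bigr)$$
is a non-zero form of degree $d-1$ on $L$. It is the cuspidal form of
Forsg{\aa}rd \cite{forsgard}.

For $x\in\C^n$ near $u$, the function
$g_x(w)=\sum_ix_ie^{\langle a_i',w\rangle}$ has a non-degenerate
critical point $w(x)$ near $0\in\C^{d-1}$. Let $\varphi(x)$ be the
critical value and $h(x)$ the Hessian determinant there. Then
$\partial_i\varphi=e^{\langle a_i',w(x)\rangle}$, and $\varphi=0$ is a
local equation of $\nabla(A)$. Let $\OO$ be the ring of germs of
holomorphic functions at $u$. Using the Morse lemma with parameters
and integrating term by term against the Gaussian, we obtain the
formal stationary phase expansion
\begin{equation}\label{phase}
I_\alpha=\int s^{|\alpha|-1}e^{sg_x(w)+\langle\alpha',w\rangle}dw
=e^{s\varphi}s^{k(\alpha)}\bigl(c_\alpha+O(s^{-1})\bigr).
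\end{equation}
Its coefficients lie in $\OO$ and, up to a fixed non-zero factor in
$c_\alpha$,
$$k(\alpha)=|\alpha|-\frac{d+1}2,\qquad
c_\alpha=e^{\langle\alpha',w(x)\rangle}\,h(x)^{-1/2}.$$
The number $k(\alpha)$ is, up to a shift, the microlocal order of
$\omega_\alpha$ in the sense of \cite{skko}.

Let $\EE$ be the cokernel of $\partial_s$ on
$e^{s\varphi}s^{k(\alpha)}\OO((s^{-1}))$; it depends only on $\chi$.
The expansion commutes with differentiation in $x$ and $s$, and it
vanishes on derivatives with respect to $w$. Moreover
$$\partial_s(sI_\alpha)=|\alpha|I_\alpha+\sum_ix_iI_{\alpha+a_i}.$$
So the classes of the $I_\alpha$ satisfy (\ref{relations}), and
$\omega_\alpha\mapsto I_\alpha$ defines a $\DD$-linear map
$\iota:\HH(\chi)\to\EE$.

\begin{lemma}\label{order}
Let $A$ be non-defective and $(A,\chi)$ thin. Then $k(\alpha)$ is a
non-negative integer for every interior $\alpha\in\chi$. Moreover,
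$\iota$ embeds $\KK(\chi)$ in $\BB=\OO[1/\varphi]/\OO$, and the most
singular term of $\iota(\omega_\alpha)$ is a non-zero constant times
$c_\alpha/\varphi^{k(\alpha)+1}$.
\end{lemma}

\begin{proof}
Take local coordinates $(\varphi,x')$ at $u$. We have
$\partial_s(e^{s\varphi}q)=e^{s\varphi}(\varphi q+\partial_sq)$.
Dividing by $\varphi$ one power of $s$ at a time, we see that each
class in $\EE$ has a unique representative $e^{s\varphi}q(x',s)$ with
$q$ independent of $\varphi$. Multiplication by $\varphi$ acts on $q$
as $-\partial_s$. So the classes killed by a power of $\varphi$ are
those for which $q$ is a polynomial in $s$. They form a module
isomorphic to $\BB$, by $q\mapsto q(x',\partial_\varphi)(1/\varphi)$.

For $I_\alpha$, the leading term of $q$ is $s^{k(\alpha)}$ times the
restriction of $c_\alpha$ to $\nabla(A)$, which is non-zero. If
$(A,\chi)$ is thin, then $Z(A,\chi)=\nabla(A)$ by
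Lemma~\ref{functorial}~i). Hence a power of $\varphi$ kills
$\iota(\omega_\alpha)$ for $\alpha$ interior, and $k(\alpha)\in\N$.
The map $\iota$ is injective on $\KK(\chi)$ because this module is
simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{support}]
Let $A$ be non-defective. If $(A,\chi)$ is thin, so is $(A,-\chi)$,
and Lemma~\ref{order} gives $\kappa(\pm\chi)\geq(d+1)/2$. The converse
is in Lemma~\ref{rank}~iii). Together with Lemma~\ref{functorial}~i),
this proves the theorem when there is one block.

We proceed by induction on the number of blocks, and assume that there
are at least two. By the first case, $Z(A^J,\chi^J)$ equals
$\nabla(A^J)$ for $J\in\Theta$ and $\C^J$ otherwise. Applying
Lemma~\ref{functorial}~ii) to the projection of $A$ onto
$\bigoplus_JA^J$, we get $Z(A,\chi)\subset Z_\Theta$. On the other
hand $Z(A,\chi)=Z_G$, where $G$ is a union of circuits. It suffices to
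show that every circuit $C\subset G$ lies in $\Theta$, for then
$Z_\Theta\subset Z_G$.

Since $\dim\Lambda_u\geq2$, the circuit $C$ does not contain all the
blocks. The polynomial $D_C$ vanishes on $Z_G$. By
Lemma~\ref{functorial}~iii) it vanishes on $Z(A^C,\chi^C)$. By
Lemma~\ref{blocks}~iii) and induction, this variety contains
$$\prod_{J\in C\cap\Theta}\nabla(A^J)\times\C^{C\setminus\Theta}.$$
As $D_C$ is $A$-homogeneous, it vanishes on $Z_{C\cap\Theta}$. By
Lemma~\ref{strata}~i), $C\cap\Theta$ is dependent. Hence
$C\subset\Theta$. The same lemma gives the codimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{polytopes}]
Part i) follows from Theorem~\ref{support} and Lemma~\ref{rank}~i).
Let $P$ be spanning, so that only $\chi=0$ occurs.

If $P$ is thin, $\Theta$ contains a circuit $C$. Then
Lemma~\ref{blocks}~iv) provides the projection in ii), with
$c=\#C-1$. Conversely, let $\pi$ be such a projection. Each lattice
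point of a free join lies in one of the factors. So $\pi A$ is a
direct sum of configurations, each of which generates the lattice of a
factor and has that factor as its convex hull. At least $c+1$ of them
are thin, so $Z(\pi A,0)$ has codimension at least $c+1$. It is
invariant under a subtorus of codimension $c$ in $T$. By
Lemma~\ref{functorial}~ii), $Z(A,0)\neq\C^n$.

If $A$ has several blocks, the linear form given by $\one_J$ shows
that $P$ has width one. If $A$ has one block and $P$ is thin, then $P$
is trivially thin, and $d$ is odd by Lemma~\ref{order}. This proves
iii). Part iv) follows from Lemma~\ref{rank}~ii), the symmetry of
$\ell^*_P$, and the inequality $\deg\ell^*_P\leq\deg P$ of \cite{bkn}.
\end{proof}

\section{Classification of stable rational functions}

A rational $A$-hypergeometric function is a solution in the
$\DD$-module $\C(x)$. The degree of a non-zero one lies in $\Z^d$, so
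we take $\chi=0$ and write $\HH=\HH(0)$, $\KK=\KK(0)$. The function is
{\em stable} if none of its iterated derivatives is zero. The
negatives of the interior points form the {\em Euler--Jacobi cone}.
Throughout this section, $\alpha$ is an interior point of $\Z^d$.

In any $\DD$-module, differentiation gives a bijection
\begin{equation}\label{contiguity}
\partial_i:\ \{\hbox{solutions of degree }-\alpha\}\ \longrightarrow\
\{\hbox{solutions of degree }-\alpha-a_i\}.
\end{equation}
Indeed, the degrees of $\C[\N A]/\langle\partial_i\rangle$ lie in
finitely many affine spaces $b+V_G$, with $b\in\N A$ and $G$ a proper
face. None of them contains $-\alpha$. By
\cite[Proposition~5.3]{mmw}, all Euler--Koszul homology of this module
vanishes at $-\alpha$. The long exact sequence then shows that
$\partial_i$ induces an isomorphism $\MM(-\alpha-a_i)\to\MM(-\alpha)$.

Let $\VV(A)$ be the space of rational solutions of degree $-\alpha$.
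By (\ref{contiguity}), its dimension $\rho(A)$ does not depend on
$\alpha$, and its non-zero elements are stable. Conversely, every
stable function has a derivative whose degree is in the Euler--Jacobi
cone. So stable rational functions exist if and only if $\rho(A)>0$.
For the empty configuration we put $\VV=\C$.

\begin{definition}
We call $A$ {\em gkz-rational} if it is non-defective and $\rho(A)>0$.
For any $A$, let $\mu(A)=|\mu(\hat0,\hat1)|$, where $\mu$ is the
M\"obius function of the lattice of flats of the dual matroid
$\mat(A)^*$.
\end{definition}

A pole along $D_A=0$ survives every differentiation. Hence, by
Lemma~\ref{poles} below, the first notion is that of \cite{rhf},
except that we include the single point.

\begin{theorem}\label{rational}
The following are equivalent:
\begin{itemize}
\item[a)] There is a stable rational $A$-hypergeometric function.
\item[b)] For every block $J$, the configuration $A^J$ is
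gkz-rational.
\item[c)] For every block $J$, the polytope $\conv(A^J)$ is trivially
thin and $\Hess_{A^J}$ is the square of a polynomial.
\end{itemize}
In that case $\rho(A)=\mu(A)$, and iterating the residue
(\ref{residue}) gives a basis of $\VV(A)$.
\end{theorem}

For an irreducible polynomial $D$, let
$\QQ_D=\C(x)/\C[x]_{\langle D\rangle}$ be the $\DD$-module of polar
parts along $D=0$.

\begin{lemma}\label{poles}
\begin{itemize}
\item[i)] A $\DD$-module $\NN$ generated by $r$ linearly independent
solutions of degree $-\alpha$ maps onto $\KK^r$.
\item[ii)] Let $0\neq f\in\VV(A)$. Each irreducible factor of the
denominator of $f$ is $D_C$ for a circuit $C\subset\Theta$. Every
block lies in one of the circuits that occur.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{simple}~ii), $\NN[\partial^{-1}]$ is a quotient of
$\HH^r$, hence a direct sum of at most $r$ copies of $\HH$. Each copy
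contains a single line of solutions of degree $-\alpha$. By
(\ref{contiguity}), the $r$ generators stay independent after
localization. So $\NN[\partial^{-1}]=\HH^r$, and the image of $\NN$ is
$\KK^r$.

Let $D$ be a factor of the denominator. The class of $f$ in $\QQ_D$
generates a module with support $\{D=0\}$, which maps onto $\KK$.
Hence $\nabla(A)\subset Z_\Theta\subset\{D=0\}$. By
Lemmas~\ref{simple}~iii) and \ref{strata}, $\{D=0\}=Z_C$, where $C$ is
a union of circuits with $\#C-\rk C=1$. Thus $C$ is a circuit.
Comparing the conormal spaces of $Z_\Theta\subset Z_C$ at $u$ gives
$C\subset\Theta$. If a block $J$ lay in none of these circuits, $f$
would be a polynomial in $x_J$ and would not be stable.
\end{proof}

\begin{lemma}\label{oneblock}
A non-defective $A$ is gkz-rational if and only if $\conv(A)$ is
trivially thin and $\Hess_A$ is a square.
\end{lemma}

\begin{proof}
By Lemma~\ref{poles}~ii) we may assume that $\conv(A)$ is trivially
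thin, so that Lemma~\ref{order} applies. Write $D=D_A$,
$\nabla=\nabla(A)$ and $k=k(\alpha)$. On $\nabla$ we have
$$e^{\langle a_i'-a_j',w(x)\rangle}=\partial_iD/\partial_jD,\qquad
D/\varphi=\partial_1D/\partial_1\varphi.$$
The vectors $a_i'-a_j'$ generate $\Z^{d-1}$. So $D/\varphi$ and all
$e^{\langle m,w(x)\rangle}$, $m\in\Z^{d-1}$, are rational functions on
$\nabla$. The map $x\mapsto(x_ie^{\langle a_i',w(x)\rangle})_i$ is a
rational retraction of $\nabla$ onto $L$, and it pulls $\Hess_A$ back
to $h$. Hence $\Hess_A$ is a square if and only if $h^{1/2}$ is
rational on $\nabla$. This holds if and only if
$q=(D/\varphi)^{k+1}c_\alpha$ is rational on $\nabla$.

Let $0\neq f\in\VV(A)$. Its polar part and $\iota(\omega_\alpha)$ are
non-zero solutions in $\BB$. The module $\BB$ is simple over the
analytic differential operators at $u$, and its endomorphisms are
scalars. Two independent solutions would therefore generate $\BB^2$,
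contradicting the multiplicity in Lemma~\ref{simple}~iii). So the two
solutions are proportional, and $q$ is a multiple of the restriction
of $D^{k+1}f$ to $\nabla$.

Conversely, let $q$ be rational on $\nabla$. The simple module $\KK$
is generated by $D^k\omega_\alpha$, whose image in $\BB$ is a non-zero
multiple of $q/D$. Hence $\KK$ embeds in $\QQ_D$. The submodule
$\C[x][1/D]/\C[x]$ meets every non-zero submodule of $\QQ_D$, so it
contains $\KK$. Lift $\omega_\alpha$ to an $A$-homogeneous
$f\in\C[x][1/D]$ of degree $-\alpha$. The toric operators send $f$ to
polynomials of negative degree, that is, to zero.
\end{proof}

\begin{lemma}\label{necessary}
If $\rho(A)>0$, then every $A^J$ is gkz-rational.
\end{lemma}

\begin{proof}
Let $0\neq f\in\VV(A)$. By Lemma~\ref{poles}~ii) every $\conv(A^J)$ is
trivially thin. By Lemma~\ref{order}, every $\Hess_{A^J}$ then has
even degree. Let $C$ be a circuit such that $f$ has a pole along
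$Z_C$. It suffices to show that $\Hess_{A^J}$ is a square for $J\in C$.

As in \cite[\S3]{rhf}, expand $f$ as a Laurent series in a variable
$x_j$, $j\notin C$. The coefficients are rational hypergeometric
functions of the other variables. One of them has a pole along
$D_C=0$, since otherwise $D_C$ would divide the numerator of $f$.
Repeating this, we find that $A_C$ is gkz-rational. So $\Hess_{A_C}$
is a square.

Let $u$ now be generic in $L_C$, and consider the form
$\sum u_iz_i^2$ on $\Row(A_C)=V_C^*$. The vectors $\one_J$, $J\in C$,
span an isotropic subspace $I$. Its orthogonal is the annihilator of
the $v_J(u)$, hence of $W_C$. This is $\bigoplus_{J\in C}\Row(A^J)$.
So $I^\perp/I$ is the orthogonal sum of the spaces
$\Row(A^J)/\C\one_J$. Passing to $I^\perp/I$ does not change the
determinant of a form modulo squares. Therefore
$\prod_{J\in C}\Hess_{A^J}(u_J)$ is a square on $L_C$.

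For generic $(u_J)\in\bigoplus_{J\in C}L^J$, Lemma~\ref{blocks}~ii)
gives non-zero rational functions $z_J$ with $(z_Ju_J)\in L_C$. Since
the degrees are even, the product is a square on
$\bigoplus_{J\in C}L^J$. Its factors involve disjoint sets of
variables, so each of them is a square.
\end{proof}

In the next two propositions $C$ is a circuit and $S=C^c$.

\begin{proposition}\label{upper}
The image of $\VV(A)$ in $\QQ_{D_C}$ has dimension at most
$\rho(A^S)$.
\end{proposition}

\begin{proof}
Write $D=D_C$. Let $r>0$ be the dimension of the image, and let
$\NN\subset\QQ_D$ be the module that it generates. By
Lemma~\ref{poles}~i), $\NN$ maps onto $\KK^r$.

Let $\F_0$ be the function field of $\nabla(A_C)$ and $\F$ its
algebraic closure. Given a $\DD$-module on which $D$ acts locally
nilpotently, localize it at the prime ideal $\langle D\rangle$ of
$\C[x_C]$, take the kernel of $D$, and extend scalars from $\F_0$ to
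$\F$. This defines a functor $\Psi$ with values in modules over the
Weyl algebra in $x_S$ over $\F$. It is exact by Kashiwara's
equivalence \cite[\S1.6]{htt}. Taking the coefficient of $1/D$
identifies $\Psi(\QQ_D)$ with $\F(x_S)$. Thus $\Psi(\NN)$ is a
submodule of $\F(x_S)$ which maps onto $\Psi(\KK)^r$.

A polynomial in $x_C$ prime to $D$ does not vanish on $\nabla(A)$, so
it acts injectively on $\KK$. Hence $\Psi(\KK)\neq0$. If $S$ is empty,
this already gives $r\leq1$. In general, the $\partial_j$, $j\in S$,
act injectively on $\Psi(\KK)$, so that
$\Psi(\KK)[\partial_S^{-1}]\neq0$.

The Euler operators of $A^S$ are Euler operators of $A$ involving only
$x_S$. So $\Psi(\NN)$ is a sum of their eigenspaces, with eigenvalues
in $\Z A^S$. Each toric operator of $A$ acts locally nilpotently on
$\NN$. Since $C$ is splitting, its two monomials have the same order
in the variables $x_C$. Let $\eta_i\in\F^*$, $i\in C$, be the class of
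$\partial_iD$. Apply a power of the operator to an element of $\NN$
with a simple pole, and take the most singular term. We see that the
operator obtained by substituting $\eta_i$ for $\partial_i$, $i\in C$,
acts locally nilpotently on $\Psi(\NN)$.

As a module over $\F[\partial_S^{\pm1}]$, the localization
$\Psi(\NN)[\partial_S^{-1}]$ is therefore supported on
$$\{y_S\ :\ (\eta,y_S)\in T(\F)\cdot\one\}.$$
This set is a finite disjoint union of cosets of the torus of $A^S$,
and the module splits accordingly. Choose a coset on which
$\Psi(\KK)[\partial_S^{-1}]$ is non-zero. The corresponding summand of
$\Psi(\NN)[\partial_S^{-1}]$ has length at least $r$. After rescaling
$x_S$, we may assume that the coset is the torus itself.

By Kashiwara's equivalence, this summand is generated by elements
killed by the toric operators of $A^S$, and we may take them
homogeneous. By Lemma~\ref{simple}~ii), it is a direct sum of at least
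$r$ copies of the module $\HH$ of $A^S$. So it contains $r$
independent solutions of one degree. After multiplication by a large
monomial in $\partial_S$, they lift to solutions in
$\Psi(\NN)\subset\F(x_S)$ with degree in the Euler--Jacobi cone of
$A^S$. The equations are defined over $\Q$, and $\F$ is isomorphic to
$\C$ as a field. Hence $r\leq\rho(A^S)$.
\end{proof}

Assume now that every $A^J$ is gkz-rational, and fix a block
$J_1\in C$. The points $\alpha^J$ and $\alpha^S$ are interior. Let
$R_J\neq0$ be a rational $A^J$-hypergeometric function of degree
$-\alpha^J$. By Lemma~\ref{poles}~ii), its denominator is
$(D^J)^{m_J}$, where $D^J$ is the discriminant of $A^J$ and
$m_J\geq1$. For $g\in\VV(A^S)$ of degree $-\alpha^S$, put
$$\Phi(x)\ =\ g(x_S)\prod_{J\in C}R_J(x_J).$$
This function is hypergeometric for the projection $A'$ of $A$ along
$W_C$. Let $T'\subset T$ be the torus of $A'$, and choose a
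decomposition $T=T'\times T''$. Then $\dim T''=\#C-1$. Consider the
hypersurfaces
$$X_J(x)\ =\ \{t\in T''\ :\ D^J(t\cdot x)=0\},\qquad J\in C.$$
Let $X(x)$ be the intersection of those with $J\neq J_1$, taken in a
fixed order. We define
\begin{equation}\label{residue}
\Res_C(g)\ =\ \sum_{\xi\in X(x)}\Res_\xi
\Bigl(t^\alpha\,\Phi(t\cdot x)\,\frac{dt}t\Bigr),
\end{equation}
where $\Res_\xi$ is the local Grothendieck residue and $dt/t$ is an
invariant volume form on $T''$. If $\#C=1$, this is just $\Phi$.

\begin{proposition}\label{lower}
$\Res_C$ is a well defined linear map $\VV(A^S)\to\VV(A)$. If
$g\neq0$, then $\Res_C(g)$ has a pole along $Z_C$. It has no pole
along $Z_{C'}$ for any other circuit $C'$ containing $J_1$.
\end{proposition}

\begin{proof}
For $C_0\subset C$, consider the variety of pairs $(t,x)$ with
$t\in X_J(x)$ for all $J\in C_0$. The map $(t,x)\mapsto(t,t\cdot x)$
identifies it with
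$T''\times\prod_{J\in C_0}\nabla(A^J)\times\C^{C_0^c}$. So it is
irreducible, and it dominates $Z_{C_0}$. Let $C_0$ be
$C\setminus\{J_1\}$ or $C$. Then the dimensions agree, so the map to
$Z_{C_0}$ is generically finite, and all points of a generic fiber are
generic. At such a point, after a translation by $T'$, the
$(t\cdot x)_J$ are independent generic points $u_J\in L^J$. The
gradient of $D^J$ at $u_J$ is a non-zero multiple of $\one_J$. Hence
the differential of $D^J(t\cdot x)$ in $t$ is a non-zero multiple of
$v_J(u)\in W_C$, where we identify $W_C$ with the cotangent space of
$T''$.

Taking $C_0=C\setminus\{J_1\}$, we see that $X(x)$ is a finite
transversal intersection for generic $x$. So (\ref{residue}) is the
trace of an algebraic function, and is rational. The toric operators
of $A$ kill $\Phi(t\cdot x)$ for every $t\in T$. Differentiating under
the integral sign, we find that they kill $\Res_C(g)$. This function
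has degree $-\alpha$ for $T'$ because $\Phi$ does, and for $T''$
because $dt/t$ is invariant.

Fix generic values of the variables outside $J_1$. Then $\Res_C(g)$ is
regular in $x_{J_1}$ unless $X(x)$ meets $X_{J_1}(x)$, which forces
$x\in Z_C$. If $J_1\in C'$, the variables outside $J_1$ are generic at
a generic point of $Z_{C'}$. This proves the last assertion.

Now let $x$ be generic in $Z_C$, and let $t_1,\dots,t_e$ be the points
of $X(x)\cap X_{J_1}(x)$. Only these contribute to the polar part.
Near $t_l$, the functions $w_J=D^J(t\cdot x)$, $J\in C\setminus\{J_1\}$,
are coordinates. Up to a constant, the local residue is obtained by
applying $\prod_{J\neq J_1}(\partial/\partial w_J)^{m_J-1}$ to
$$(\hbox{a unit independent of }x_S)\cdot g(t\cdot x_S)\,
w_{J_1}^{-m_{J_1}}$$
and setting these coordinates to zero. The resulting restriction of
$w_{J_1}=D^{J_1}(t\cdot x)$ is a local equation of $Z_C$. Since the
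$v_J(u)$ form a circuit, all $\partial w_{J_1}/\partial w_J$ are
non-zero. So the term of order $1+\sum_{J\in C}(m_J-1)$ in the polar
part of $\Res_C(g)$ has coefficient
\begin{equation}\label{leading}
\sum_{l=1}^e c_l\,g(t_l\cdot x_S),
\end{equation}
where the $c_l$ are non-zero and depend only on $x_C$.

It remains to see that (\ref{leading}) is not identically zero in
$x_S$. Multiplying $t_l$ by an element of $T'$ only rescales its term.
In this way we can arrange first that $(t_l\cdot x)_C\in L_C$, and
then that $t_l^{a_i}=\partial_iD_C(x)$ for all $i\in C$. The $t_l$ now
act in the same way on $x_C$ and are distinct modulo $T'$. So their
actions on $x_S$ lie in distinct cosets of the torus of $A^S$. The
function $g(t_l\cdot x_S)$ is killed by the ideal of the corresponding
coset in $\C[\partial_S]$, and these ideals are comaximal in
$\C[\partial_S^{\pm1}]$. Hence some operator kills all terms of
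(\ref{leading}) but the first, and acts on the first as a monomial in
$\partial_S$. Since $g$ is stable, (\ref{leading}) is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rational}]
Lemma~\ref{oneblock} shows that b) and c) are equivalent, and
Lemma~\ref{necessary} that a) implies b). Assume b), and fix a block
$J_1$. By Proposition~\ref{lower}, the map
$$\sum_C\Res_C\ :\ \bigoplus_{C\ni J_1}\VV(A^{C^c})\ \longrightarrow\
\VV(A)$$
is injective. By Lemma~\ref{poles}~ii), $\VV(A)$ embeds in
$\bigoplus_{C\ni J_1}\QQ_{D_C}$. So Proposition~\ref{upper} shows that
the map is bijective.

The blocks of $A^{C^c}$ again satisfy b). The sets $C^c$ are the
hyperplanes of $\mat(A)^*$ which avoid $J_1$, and by
Lemma~\ref{blocks}~iv) the restriction of $\mat(A)^*$ to $C^c$ is
$\mat(A^{C^c})^*$. Weisner's theorem \cite[\S\S3.9--3.10]{stanley}
gives
$$\mu(A)\ =\ \sum_{C\ni J_1}\mu(A^{C^c}).$$
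By induction $\rho(A)=\mu(A)$, and iterated residues form a basis.
The M\"obius invariant of a geometric lattice is non-zero, so a)
holds.
\end{proof}

For a non-defective $A$ we get $\rho(A)\leq1$. This extends the
dimension statement of \cite[Theorem~3.8]{cd} to all essential Cayley
configurations. We also obtain the following analogue of
\cite[Conjecture~5.7]{rhf}. In it, the functions $R_J$ of the blocks
take the place of the reciprocals of polynomials in a toric residue.

\begin{corollary}
In any degree, the space of rational $A$-hypergeometric functions
modulo unstable ones has dimension at most $\rho(A)$. Every non-zero
rational $A$-hypergeometric function has a non-zero iterated
derivative which is a constant, or a linear combination of iterated
residues (\ref{residue}) for a face of $A$.
\end{corollary}

\begin{proof}
Differentiate until the degree lies in the Euler--Jacobi cone. By
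(\ref{contiguity}), exactly the unstable functions are killed. This
gives the bound. A non-zero solution generates a graded
$\C[\N A]$-module, and an associated prime of it corresponds to a face
$G$. So some derivative depends only on $x_G$ and is a stable
$A_G$-hypergeometric function. A further derivative lies in
$\VV(A_G)$, and Theorem~\ref{rational} applies.
\end{proof}

\begin{example}
Let $A_1,A_2,A_3$ be non-defective configurations, with convex hulls
$Q_j$ and discriminants $D_j$. Let $A$ be the support of
$$\sum_{j=1}^3\bigl(F_j(y_j)+t\,G_j(y_j)\bigr),$$
where $y_1,y_2,y_3$ are disjoint groups of variables and $F_j,G_j$ are
generic with support $A_j$. Then $P=\conv(A)$ is the product of a unit
segment and the free join of the $Q_j$. The variety $\nabla(A)$ is the
closure of the locus where the three polynomials $D_j(F_j+tG_j)$ have
a common root, so it has codimension two. The blocks are the three
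groups of monomials, and the $j$-th configuration $A^J$ is $A_j$ with
every point doubled. Each $W_J$ is the line of exponents of $t$. Hence
the circuits are the three pairs of blocks, and $\mu(A)=2$.

By Theorem~\ref{support}, $P$ is thin if and only if at least two of
the $Q_j$ are trivially thin. Let $\Delta_p$ be the unit $p$-simplex,
and take all lattice points of $Q_1=Q_2=2\Delta_2$ and
$Q_3=3\Delta_2$. Then $P$ has dimension $9$ and degree $5$. It is
thin, but it is neither trivially thin nor a free join. If instead all
three $Q_j$ equal $2\Delta_2$, every block is trivially thin. There is
still no stable rational function, because the Hessian of $2\Delta_2$
is the discriminant of a binary quadratic form, which is not a square.

Finally, let $A_j=\Delta_p\times\Delta_p$. We regard $F_j$ and $G_j$
as square matrices of size $p+1$, and we may take
$R_J=1/\det(F_j+G_j)$ \cite{rhf}. For an integer $a$ with $0<a<3p+3$,
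the residues of
$$\frac{t^{a}}{\det(F_1+tG_1)\,\det(F_2+tG_2)\,\det(F_3+tG_3)}\
\frac{dt}t,$$
summed over the roots of the second determinant and over those of the
third, form a basis of the rational solutions in their degree. For
$p=0$ and $a=1$, the polytope is a triangular prism. Writing
$[jk]=G_jF_k-F_jG_k$, the basis is
$$\frac{G_2}{[21]\,[23]}\,,\qquad\frac{G_3}{[31]\,[32]}\,.$$
\end{example}

\end{document}
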